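# Classification of single-bubble blow-up rates for the three-dimensional energy-critical nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study radial solutions of the focusing energy-critical Schrödinger equation on $\mathbb R^3$ that concentrate one ground state, at a scale $\lambda(t)$, in finite time $T$. For data in $\dot H^1\cap\dot H^3$, we prove that either $\lambda(t)\sim(T-t)^2$ with convergent phase, or $\lambda(t)\lesssim(T-t)^{5/2}$. For data in $\dot H^1\cap\dot H^{2L+1}$, we prove that either
$$\lambda(t)\sim(T-t)^{2k},\qquad 1\le k\le L,$$
with convergent phase, or $\lambda(t)\lesssim(T-t)^{2L+\frac12}$, provided that the scale does not *bounce*. This condition holds for every monotone scale and every scale of the form $(T-t)^{\nu+o(1)}$. In particular, the blow-up exponent of a smooth solution is an even integer whenever it exists and is finite.

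The equation is not integrable. The proof rests on a scale-invariant Strichartz estimate around a ground state with slowly varying parameters. It requires no spectral assumption.

## 1. Introduction

We consider radial solutions of
$$i\partial_tu+\Delta u+3|u|^4u=0,\qquad u(0)=u_0,\qquad (t,x)\in[0,T)\times\mathbb R^3.\tag{NLS}$$
The coefficient $3$ is a normalization. The equation is invariant under phase rotation and under the scaling that preserves $\dot H^1$. Its ground states are
$$W_z(x)=\frac{z}{\sqrt{|z|^4+|x|^2}}=\frac{e^{i\gamma}}{\sqrt\lambda}W_1\Big(\frac x\lambda\Big),\qquad z=\lambda^{1/2}e^{i\gamma}\in\mathbb C\setminus\{0\}.$$

### 1.1. Bubbling and the classification problem

The radial dynamics below, at, and slightly above the ground state energy were studied by Kenig–Merle [KeM], Duyckaerts–Merle [DM] and Nakanishi–Roy [NR]. Ortoleva–Perelman [OP] constructed solutions that concentrate in infinite time. Schmid [S] obtained finite-time concentration at a continuum of rates, without smoothness. Recently T. Kim [Ki2] constructed smooth single-bubble solutions with quantized rates. These works leave open whether regularity of the data *forces* quantization.

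For parabolic equations, classifications of bubbling rates include [Mi, KiM, JK]. Among dispersive equations, K. Kim [Ki1] proved rigidity of a single rate for the equivariant Chern–Simons–Schrödinger equation. The first result that identifies infinitely many rates is due to Jeong, Kim, Kim and Kwon [JKKK]. They showed that single-bubble $H^{2L+1}$ solutions of the Calogero–Moser derivative NLS satisfy either $\lambda\sim(T-t)^{2k}$ with $k\le L$, or $\lambda\lesssim(T-t)^{2L+3/2}$. They also observed that the numerology of that model resembles that of (NLS).

Their higher Sobolev bounds come from an infinite hierarchy of conservation laws. Equation (NLS) has no such hierarchy, and we obtain these bounds from dispersion instead.

### 1.2. Main result

Let $\delta_0>0$ be a sufficiently small absolute constant.

**Assumption 1.1** (Single-bubble blow-up). The radial solution $u$ is defined on $[0,T)$ with $T<\infty$. There are a radial $u^*\in\dot H^1$ and nonzero complex numbers $z_*(t)$, tending to $0$ as $t\to T$, such that
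$$\limsup_{t\to T}\|u(t)-W_{z_*(t)}-u^*\|_{\dot H^1}\le\delta_0.$$

The radiation $u^*$ may be large, and convergence is not assumed.

**Definition 1.2.** The scale $\lambda_*=|z_*|^2$ is *non-bouncing* if, for every $\epsilon>0$ and all $t$ sufficiently close to $T$,
$$\lambda_*(t)\ge\sup_{t\le t'<T}\lambda_*(t')^{1+\epsilon}.$$
Otherwise it is *bouncing*. Multiplying $\lambda_*$ by a factor bounded above and below does not affect this property.

**Theorem 1.3** (Classification of single-bubble blow-up rates). *Let $L\ge1$, and let $u$ satisfy Assumption 1.1 with $u_0\in\dot H^1\cap\dot H^{2L+1}$. If $L\ge2$, suppose also that the scale is non-bouncing. Then there is $z(t)=\lambda(t)^{1/2}e^{i\gamma(t)}$, with $|z/z_*-1|\lesssim\delta_0$, such that $u(t)-W_{z(t)}$ converges in $\dot H^1$ and stays bounded in $L^\infty$ as $t\to T$. Moreover, exactly one of the following holds.*

1. ***Quantized regime.*** *For some integer $1\le k\le L$, some $c_*>0$ and some $\gamma^*\in\mathbb R/2\pi\mathbb Z$,*
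$$\lambda(t)=c_*(T-t)^{2k}\big(1+O((T-t)^{1/4})\big),\qquad\gamma(t)=\gamma^*+O((T-t)^{1/4}).$$
2. ***Exotic regime.*** *$\lambda(t)\lesssim(T-t)^{2L+\frac12}$.*

The case $L=1$ has no condition on the scale. It gives the universal bound $\|u(t)\|_{L^\infty}\gtrsim(T-t)^{-1}$.

**Corollary 1.4** (Smooth solutions). *Let $u$ satisfy Assumption 1.1 with $u_0\in\bigcap_{n\ge1}\dot H^n$. Then one of the following holds:*

1. *$u$ is in a quantized regime for some $k\ge1$;*
2. *$\lambda(t)\lesssim(T-t)^n$ for every $n$;*
3. *the scale is bouncing, and $\lambda(t)\lesssim(T-t)^{5/2}$.*

**Corollary 1.5** (Quantization of the exponent). *Let $u$ satisfy Assumption 1.1 with $\lambda_*(t)=(T-t)^{\nu+o(1)}$. If $u_0\in\dot H^1\cap\dot H^{2L+1}$ for some $L\ge1$ with $2L+\frac12>\nu$, then $\nu$ is a positive even integer and $u$ is in a quantized regime.*

### 1.3. Comments on Theorem 1.3

*Remark 1.6 (Classification of quantized rates).* To our knowledge, this is the first classification of infinitely many blow-up rates for (NLS). Corollary 1.5 shows that smooth data cannot produce a continuum of exponents as in [S], nor a logarithmic correction to a power law. Some restriction on the bubbles is natural: for the critical wave equation, Kadar [Ka] found smooth non-radial multi-bubble solutions whose rates are not quantized.

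*Remark 1.7 (What is not proved).* For $L\ge2$ we do not obtain an unconditional dichotomy as in [JKKK]. We neither exclude nor construct the last two alternatives of Corollary 1.4. A bouncing solution would repeatedly come close to collapse and then re-expand by a power of its scale. The non-bouncing condition is necessary for the quantized regime, and it is used only in Proposition 5.2.

*Remark 1.8 (Method).* The variable $z=\lambda^{1/2}e^{i\gamma}$, and the identification of the rate with its first nonzero Taylor coefficient, are taken from [JKKK]. Deducing local decay for a slowly varying operator from a frozen resolvent estimate is in the spirit of [MST]. Embedded eigenvalues were excluded by ODE arguments for other Schrödinger equations in [P, KS, LY]. Here we use the positivity of an explicit kernel.

### 1.4. Strategy of the proof

*1. Linear estimate.* Away from the bubble, $ru$ behaves like a one-dimensional wave with a Neumann condition and boundary value $z(t)$. Its derivative therefore behaves like a Dirichlet wave, whose local kernel decays at the integrable rate $t^{-3/2}$. This allows us to freeze $z$ on long time windows.

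*2. Decomposition.* We define $z$ by a relaxation equation rather than by orthogonality conditions. The radiation $g=r(u-W_z)$ and all its time derivatives then solve equations with the same linear part.

*3. Radiation estimates.* We bound $\partial_t^jg$ in the energy norm by induction on $j$. Each step uses the vanishing of the earlier Taylor coefficients of $z$.

*4. Identification of the rate.* The bound on $\partial_t^jg$ yields a Taylor expansion of $z$ of order $j+\frac14$ at $T$.

**Organization of the paper.** Section 2 fixes notation and Section 3 describes the linearized flow. Sections 4 and 5 contain the modulation and radiation estimates. Section 6 proves the main results, and Section 7 proves the linear estimate.

## 2. Notation and preliminaries

Implicit constants are absolute in Sections 2, 3 and 7, in Lemma 4.1, and in the proof of Lemma 4.2. Elsewhere they may depend on $u$ and $L$. We write $\tau=T-t$, $\lambda=|z|^2$, $y=r/\lambda$ and $R=r+\lambda$. The rescaled time $s$ is defined by $ds=\lambda^{-2}dt$ and vanishes at the initial time under consideration.

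**Reduction to the half-line.** Let $\mathcal E$ be the space of functions on $[0,\infty)$ with $h(0)=0$ and $\|h\|_{\mathcal E}=\|h_r\|_{L^2}<\infty$. Put $[h]=|h_r|+|h|/r$. Then
$$|h(r)|\le r^{1/2}\|h\|_{\mathcal E},\qquad \|[h]\|_{L^p}\lesssim\|h_r\|_{L^p}\quad(p=2,\infty).$$
Multiplication by $r$ identifies radial $\dot H^1(\mathbb R^3)$ with $\mathcal E$. With $\mathcal F(u)=3|u|^4u$, the function $w=ru$ solves
$$iw_t+w_{rr}+r\mathcal F(w/r)=0.$$
By persistence of regularity [T], data in $\dot H^1\cap\dot H^{2L+1}$ give $\partial_t^jw\in C([0,T);\mathcal E)$ for $j\le L$.

**Profiles and operators.** Set
$$P_z=rW_z=zq(r/\lambda),\qquad q=\frac y{\sqrt{1+y^2}},\qquad\phi=q-2yq'.$$
Both $q$ and $\phi$ tend to $1$ at infinity, with derivatives $O(\langle y\rangle^{-3})$. The real differential $dP_z$ satisfies $dP_1[\zeta]=\phi\operatorname{Re}\zeta+iq\operatorname{Im}\zeta$. Let
$$V_zh=9|W_z|^4h+6|W_z|^2W_z^2\bar h,\qquad L_+=-\partial_y^2-\frac{15}{(1+y^2)^2},\qquad L_-=-\partial_y^2-\frac3{(1+y^2)^2}.$$
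Then $L_+\phi=L_-q=0$.

Fix a real $\chi\in C_c^\infty((0,1))$ with $\int\chi q=\int\chi\phi=1$, and put $\ell_\lambda h=\int h(\lambda y)\chi(y)\,dy$. Thus $\ell_\lambda P_z=z$ and $\ell_\lambda dP_z[\zeta]=\zeta$. Define
$$A_zh=V_zh+i\lambda^{-2}dP_z[\ell_\lambda h],\qquad B_zv=\partial_r\Big(A_z\int_0^rv\Big).$$

**Function spaces.** Let
$$\|v\|_{H_\lambda}=\lambda^{-1}\|\langle r/\lambda\rangle^{-2}v\|_{L^2},\qquad\|F\|_{H^*_\lambda}=\lambda\|\langle r/\lambda\rangle^2F\|_{L^2}.$$
By Hardy's inequality and scaling, for $\tilde z/z$ close to $1$,
$$\|B_z\|_{H_\lambda\to H_\lambda^*}\lesssim1,\qquad\|B_z-B_{\tilde z}\|_{H_\lambda\to H^*_\lambda}\lesssim|\tilde z/z-1|.\tag{2.1}$$
On a time interval, put $X=L^2_tH_{\lambda(t)}$ and $Y=L^2_tH^*_{\lambda(t)}$, and define
$$\|h\|_S=\|h_r\|_{L^\infty_tL^2_r}+\|h_r\|_{L^4_tL^\infty_r}+\|h_r\|_X,\qquad\|f\|_N=\|f_r\|_{L^1_tL^2_r+Y}.$$

We use three standard facts:

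- A solution of $iv_t+v_{rr}=F$ on $\mathbb R$, with data in $L^2$ and $F\in L^1L^2$, lies in $L^4_tL^\infty_r$ [T].
- On bounded time intervals, it also lies in $L^2_tH^{1/2}_{\rm loc}$ [CS].
- If an integral operator in time is bounded from $L^p_t$ to $L^q_t$ with $p<q$, then so is its retarded part [CK].

## 3. Linearized dynamics

### 3.1. The frozen operator

**Lemma 3.1** (No embedded eigenvalues or resonances). *Let $k>0$, and suppose that*
$$L_+f_1=k^2f_2,\qquad L_-f_2=k^2f_1,\qquad f_1(0)=f_2(0)=0.$$
*Suppose also that $(f_1+f_2)'=ce^{iky}+o(1)$ for some $c$, and that $(f_1-f_2)'\to0$, as $y\to\infty$. Then $f_1=f_2=0$.*

*Proof.* The potentials are integrable. By Levinson's theorem [CL, Ch. 3, Thm. 8.1], the system has a basis of solutions asymptotic, together with their derivatives, to $e^{\pm iky}(1,1)$ and $e^{\pm ky}(1,-1)$. The hypotheses exclude $e^{-iky}$ and $e^{ky}$. The quantity $\operatorname{Im}(\bar f_1f_1'+\bar f_2f_2')$ is constant and vanishes at $0$, which excludes $e^{iky}$. It remains to show that the real solution asymptotic to $e^{-ky}(1,-1)$ has $f_2(0)\ne0$.

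Put $y=\tan\theta$, $a=f_1\cos\theta$ and $b=-f_2\cos\theta$. On $[0,\pi/2)$ the system becomes
$$a''+16a=k^2b\sec^4\theta,\qquad b''+4b=k^2a\sec^4\theta.$$
Both functions vanish to infinite order at $\pi/2$. Solving both equations from that endpoint gives
$$b(\theta)=\frac{k^4}8\int_\theta^{\pi/2}\Gamma(\theta,\vartheta)\,b(\vartheta)\sec^4\vartheta\,d\vartheta,$$
where
$$\Gamma(\theta,\vartheta)=\int_\theta^\vartheta\sin2(x-\theta)\,\sin4(\vartheta-x)\,\sec^4x\,dx.$$
Let $d=\vartheta-\theta\in(0,\pi/2)$ and $x_*=\max(\theta,\vartheta-\pi/4)$. The product of sines is negative for $x<x_*$ and positive for $x>x_*$, while $\sec^4$ is increasing. Hence
$$\Gamma\ge\sec^4x_*\int_0^d\sin2x\,\sin4(d-x)\,dx=\frac{\sec^4x_*}3\sin2d\,(1-\cos2d)>0.$$
Since $b>0$ near $\pi/2$, the integral equation shows that $b$ has no largest zero in $[0,\pi/2)$. Thus $b(0)>0$. ∎

Write $\hat v(\omega)=\int e^{i\omega t}v\,dt$, and let $k=\sqrt\omega\in[0,\infty)\cup i[0,\infty)$. Let $r_<$ and $r_>$ be the minimum and maximum of $r,r'$. For $F\in L^2_tH_1^*$ and $\psi\in L^2_t$, define
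$$\widehat{\mathcal D(F,\psi)}=e^{ikr}\hat\psi+\int_0^\infty\frac{\sin kr_<}ke^{ikr_>}\hat F(r')\,dr',\qquad\widehat{\mathcal T(F,\psi)}=ik\hat\psi+\int_0^\infty e^{ikr'}\hat F(r')\,dr'.\tag{3.1}$$
Then $v=\mathcal D(F,\psi)\in L^2_tH_1$ is the retarded solution of $iv_t+v_{rr}+F=0$ with $v(t,0)=\psi$. Its Neumann trace is $v_r(t,0)=\mathcal T(F,\psi)$. The retarded solution with $v_r(t,0)=0$ has Green function
$$G_k(r,r')=\frac ik\cos(kr_<)e^{ikr_>}.$$

**Lemma 3.2** (Frozen estimate). *For constant $z$ and $v=\mathcal D(F,\psi)$,*
$$\|v\|_{L^2_tH_\lambda}\lesssim\|F-B_zv\|_{L^2_tH_\lambda^*}+\lambda^{1/2}\|\mathcal T(F,\psi)\|_{L^2_t}.$$

*Proof.* By symmetry we may take $z=1$. By Plancherel, it suffices to prove the estimate uniformly in $\omega\ge0$ for the pair $a=(\hat v(\omega),\overline{\hat v(-\omega)})$. We use the same letters $F$ and $B_1$ for pairs.

If the estimate fails, there are sequences $\omega_n$, $a_n$, $F_n$ with
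$$\|a_n\|_{H_1}+|a_n(0)|=1,\qquad \|F_n-B_1a_n\|_{H_1^*}+|a_n'(0)|\to0.$$
In particular $F_n$ is bounded in $H_1^*$. The representation through $G_k$ gives $\|a_n\|_{L^\infty}\lesssim\omega_n^{-1/2}$, so we may assume that $\omega_n\to\omega<\infty$.

By (3.1), $a_n$ is bounded in $W^{1,\infty}$. A subsequence therefore converges locally uniformly and in $H_1$. Its limit $a\ne0$ satisfies (3.1) with $F=B_1a$, and $a'(0)=0$.

Write $a=(h_1'+ih_2',\,h_1'-ih_2')$ with $h_1(0)=h_2(0)=0$. Integrating the equation for $a$ from $0$ gives
$$L_+h_1=i\omega h_2-q\,\ell_1h_2,\qquad L_-h_2=-i\omega h_1+\phi\,\ell_1h_1.\tag{3.2}$$

Suppose $\omega>0$. Put
$$f_1=h_1+\tfrac i\omega\phi\,\ell_1h_1,\qquad f_2=i\big(h_2+\tfrac i\omega q\,\ell_1h_2\big).$$
By (3.1) and (3.2), these satisfy the hypotheses of Lemma 3.1, so they vanish. Applying $\ell_1$ gives $(1+i/\omega)\ell_1h_j=0$, and therefore $h_1=h_2=0$.

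Suppose $\omega=0$. By (3.1), $h_j=O(y)$ and $h_j''\to0$. Letting $y\to\infty$ in (3.2) gives $\ell_1h_j=0$. Then $h_1$ and $h_2$ are multiples of $\phi$ and $q$, and again they vanish.

Both cases contradict $a\neq0$. ∎

### 3.2. Slowly varying parameters

**Proposition 3.3** (Linear estimate). *There are absolute constants $J\ge1$ and $\delta_1,\epsilon_1>0$ with the following property. Let $z\in C^1([t_0,T);\mathbb C\setminus\{0\})$ satisfy $|z_s|\le\delta_1|z|$, with $s\to\infty$ as $t\to T$. Let $h\in C([t_0,T);\mathcal E)$ solve*
$$ih_t+h_{rr}+A_zh=f,\qquad f\in L^1_{\rm loc}([t_0,T);\mathcal E).$$

1. *For $t_1<T$, put $I(t_1)=\{t\in[t_0,t_1]:s(t)\ge s(t_1)-3J\}$. Then*
$$\|h\|_{S(t_0,t_1)}\lesssim\|h(t_0)\|_{\mathcal E}+\|f\|_{N(t_0,t_1)}+\|h_r\|_{X(I(t_1))}.\tag{3.3}$$
2. *Let $K(t)$ be a positive $C^1$ function with $K\ge\|h(t_0)\|_{\mathcal E}$ and $0\le K_s\le\epsilon_1K$. Suppose that, for all $t<T$,*
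$$\|f\|_{N(t_0,t)}\le K(t)+\epsilon_1\|h\|_{S(t_0,t)}.$$
*Suppose also that, for every $\varphi\in C_c^\infty((0,\infty))$,*
$$|z|^{-1}\Big|\int h(t,\lambda y)\varphi(y)\,dy\Big|\le e^{o(s)}\quad\text{as }t\to T.\tag{3.4}$$
*Then $\|h\|_{S(t_0,t)}\lesssim K(t)$.*

The last term in (3.3) accounts for the unstable mode of the ground state. The proof is given in Section 7.

## 4. Decomposition and modulation estimates

From now on, $u$ satisfies Assumption 1.1 and $u_0\in\dot H^1\cap\dot H^{2L+1}$.

### 4.1. Decomposition

Choose $\varphi\in C_c^\infty((0,\infty))$ close to $ru^*$ in $\mathcal E$, and then $t_0$ close to $T$, so that
$$\|w-\varphi-P_{z_*}\|_{\mathcal E}\le2\delta_0\quad\text{on }[t_0,T).$$
Fix $r_0\le1$ with $\varphi=0$ on $(0,r_0]$. By increasing $t_0$, we may assume that $|z_*|$ is as small as we wish. Define $z$ and $g$ by
$$z'=\lambda^{-2}(\ell_\lambda w-z),\qquad z(t_0)=z_*(t_0),\qquad g=w-P_z.$$
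Then $z\in C^{L+1}$, and
$$z'=\lambda^{-2}\ell_\lambda g,\qquad ig_t+g_{rr}+A_zg+\mathcal R=0,\tag{4.1}$$
where
$$\mathcal G=r\big(\mathcal F(u)-\mathcal F(W_z)\big),\qquad\mathcal R=\mathcal G-V_zg.$$

**Lemma 4.1.** *The function $z$ is defined on $[t_0,T)$, and*
$$|z/z_*-1|+\|g-\varphi\|_{\mathcal E}+|z_s/z|\lesssim\delta_0.$$
*Moreover, $s\to\infty$ as $t\to T$.*

*Proof.* Fix a small absolute constant $\delta'\gg\delta_0$, and work on a maximal interval where $\|g-\varphi\|_{\mathcal E}\le\delta'$. On this interval $|z_*/z-1|\lesssim\delta'$. Put $\xi=z_s/z=\ell_\lambda g/z$.

For $r\le\lambda$, the function $w$ differs from the stationary solution $P_{z_*}$ by $O(\delta_0|z|)$. Testing the equation for $w$ therefore gives $\ell_\lambda(\partial_sw)=O(\delta_0|z|)$. Using $\ell_\lambda dP_z[z_s]=z_s$, we obtain
$$\xi_s=-\xi+O(\delta_0+\delta'|\xi|),\qquad\xi(t_0)=O(\delta_0).$$
Hence $|\xi|\lesssim\delta_0$. On the other hand,
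$$\xi=z_*/z-1+O(|z_*/z-1|^2+\delta_0).$$
It follows that $|z_*/z-1|\lesssim\delta_0$, and then $\|g-\varphi\|_{\mathcal E}\lesssim\delta_0$. This closes the continuity argument.

On compact time intervals, $w$ stays in a compact subset of $\mathcal E$, so $|z_*|$ is bounded below. Thus $z$ extends to $[t_0,T)$. Finally, $|(\lambda^2)'|\lesssim\delta_0$ and $\lambda\to0$ give $\lambda^2\lesssim\tau$. Hence $s\to\infty$. ∎

We use the notation
$$g_a=\partial_t^ag,\qquad E_a=\|g_a\|_{\mathcal E},\qquad\mu_a=\|[g_a]\|_{L^\infty},\qquad p_0=\frac{|z|}R,\qquad\Pi=p_0^3+[g]^3.$$

**Lemma 4.2** (Critical bound). *For $t_0$ close to $T$, we have $\|g\|_{S(t_0,T)}<\infty$ and $\lambda^{-1}=e^{o(s)}$. Moreover, on any subinterval of $[t_0,T)$ and for any function $a(t)$,*
$$\|a\,\Pi\|_{L^1L^2+Y}\lesssim\|a\|_{L^2_t}.\tag{4.2}$$

*Proof.* Since $\|p_0^3\|_{H_\lambda^*}\lesssim1$, we have
$$\|a\,\Pi\|_{L^1L^2+Y}\lesssim\|a\|_{L^2_t}\big(1+\|[g]^3\|_{L^2L^2}\big).$$
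The function $h=g-\varphi$ solves the equation of Proposition 3.3 with $f=-\mathcal R-\varphi_{rr}-V_z\varphi$, and $|\mathcal R_r|\lesssim\Pi[g]^2$.

Let $\Sigma(t)=\|h\|_{S(t_0,t)}$, and let $o(1)$ denote a quantity that tends to zero as $t_0\to T$. Then
$$\|\mu_0\|_{L^4(t_0,t)}\lesssim\Sigma+o(1),\qquad\|[g]^3\|_{L^2L^2}\lesssim\Sigma^3+o(1).$$
The last term of (3.3) is $O(J^{1/2}\delta_0)$. Therefore
$$\Sigma\lesssim\delta_0+o(1)+\Sigma^2+\Sigma^5,$$
and continuity in $t$ gives $\Sigma\lesssim\delta_0$. This proves the first claim and (4.2).

Finally, (4.1) gives $\int|z_s/z|^2ds\lesssim\|h_r\|_X^2<\infty$. Hence $|\log\lambda|=O(1+s^{1/2})$. ∎

### 4.2. Equations for the time derivatives

For $a\ge1$, put
$$\omega_a=\sum_{a_1+\dots+a_n=a}\ \prod_{i=1}^n\frac{|z^{(a_i)}|}{|z|},$$
where all $a_i\ge1$. Let $\omega_a'$ be the part of this sum with $n\ge2$, and set
$$p_a=\frac{|z^{(a)}|}R+\lambda\omega_a'p_0^3\lesssim\frac{|z|\omega_a}R.$$
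By homogeneity and the expansion $P_z=z+O(|z|^5/r^2)$, we have, for $a\ge0$,
$$|\partial_t^aW_z|+r|\partial_r\partial_t^aW_z|\lesssim p_a.$$

A *product of order $j$* is an expression
$$[g_{a_0}]\,\pi_{a_1}\pi_{a_2}\pi_{a_3}\pi_{a_4},\qquad a_0+\dots+a_4=j,$$
in which each $\pi_a$ is either $p_a$ or $[g_a]$. Note that any three factors of index $0$ have product $O(\Pi)$.

By the Leibniz rule, $|\partial_r\partial_t^j\mathcal G|$ is bounded by a sum of products of order $j$. The same is true of $|\partial_t^j\mathcal G|/r$, with $|g_a|/r$ in place of $[g_a]$. Subtracting $V_zg_j$ removes the product $[g_j]p_0^4$.

For $\varrho\ge\lambda$, define
$$\alpha_a(\varrho)=\sup_{r\le\varrho}\frac{[g_a]}R,\qquad\alpha_a=\alpha_a(\infty).$$
Differentiating (4.1) gives $i\partial_tg_j+\partial_r^2g_j+A_zg_j=f_j$, where
$$|\partial_rf_j|\lesssim p_0^3\sum_{a=1}^j|z|\omega_a\,\alpha_{j-a}(\lambda)+\sum\big(\text{products of order }j\text{ other than }[g_j]p_0^4\big).\tag{4.3}$$
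The first sum comes from the derivatives that fall on the operator $\lambda^{-2}dP_z[\ell_\lambda\,\cdot\,]$.

If $E_0,\dots,E_{j-1}$ are bounded, then $g_j$ satisfies (3.4). Indeed, the first equation in (4.1) bounds $z',\dots,z^{(j)}$ by powers of $\lambda^{-1}$. The identity
$$g_j=-\partial_t^jP_z+i\partial_r^2g_{j-1}+i\partial_t^{j-1}\mathcal G\tag{4.4}$$
then bounds the pairing in (3.4) by a power of $\lambda^{-1}$, which is $e^{o(s)}$.

**Lemma 4.3** (Inner estimate). *Let $0\le a<L$ and $\lambda\le\varrho\le r_0$. Let $\Sigma_a$ be the sum of the products of order $a$ that contain no factor $[g_a]$. Then*
$$\alpha_a(\varrho)\lesssim|z|\omega_{a+1}+\sup_{r\le\varrho}|g_{a+1}|+\sum_{b=1}^a\omega_b\,\alpha_{a-b}(\lambda)+\sup_{r\le\varrho}\frac1R\int_0^rr'\Sigma_a\,dr'.\tag{4.5}$$

*Proof.* Suppose first that $h(0)=0$ and $h_{rr}+V_zh=G$. Write $h=dP_z[\zeta]+\tilde h$ with $\tilde h(0)=\tilde h_r(0)=0$. Since $\int r|W_z|^4dr\lesssim1$, Gronwall's inequality gives $[\tilde h](r)\lesssim\int_0^r|G|$. Also $\zeta=\ell_\lambda h-\ell_\lambda\tilde h$. Thus
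$$\sup_{r\le\varrho}\frac{[h]}R\lesssim\lambda^{-2}|\ell_\lambda h|+\sup_{r\le\varrho}\frac1R\int_0^r|G|.$$

We apply this to $h=g_a$. By (4.4),
$$G=-ig_{a+1}-i\partial_t^{a+1}P_z-(\partial_t^a\mathcal G-V_zg_a).$$
Differentiating the first equation in (4.1) gives
$$\lambda^{-2}\ell_\lambda g_a=z^{(a+1)}+O\Big(\sum_{b=1}^a\omega_b\alpha_{a-b}(\lambda)\Big).$$
The terms of $G$ that contain $g_a$ are bounded by $|g_a|\,(p_0^3|g|/r+|g|^4/r^4)$. They contribute $O(\delta_0\alpha_a(\varrho))$, because Lemma 4.1 and Hardy's inequality give
$$\int_0^{r_0}r\Big(p_0^3\frac{|g|}r+\frac{|g|^4}{r^4}\Big)dr\lesssim\delta_0.$$
The constants in this contribution are absolute, so it can be absorbed. ∎

### 4.3. Regularity of the parameter

Fix $\chi_0\in C_c^\infty((1,2))$ with $\int\chi_0=1$, and put $\langle h\rangle_\varrho=\int h(\varrho y)\chi_0(y)\,dy$. Let $w_j=\partial_t^jw$. For $\varrho\ge\lambda$,
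$$\langle w_j\rangle_\varrho=z^{(j)}+\langle g_j\rangle_\varrho+O\big(\lambda^2\varrho^{-2}|z|\omega_j\big),\qquad\partial_t\langle w_j\rangle_\varrho=i\langle\partial_r^2g_j+\partial_t^j\mathcal G\rangle_\varrho.\tag{4.6}$$

**Lemma 4.4** (Modulation estimates). *Let $1\le j\le L$. Suppose that $E_a$ and $z^{(a)}$ are bounded for $a<j$, and that $\lambda\omega_a'$ is bounded for $a\le j$.*

1. *For $t$ close to $T$, we have $|z^{(j)}|\lesssim1+E_j$.*
2. *Suppose in addition that $E_j$ and $\alpha_0$ are bounded. If $I\subset[t_0,T)$ is a short interval of length $\varrho^2$ with $\sup_I|z|\lesssim\varrho^{2j}$, then $\operatorname{osc}_Iz^{(j)}\lesssim\varrho^{1/2}$.*

*Proof.* The second identity in (4.6), at order $j-1$, gives $\langle w_j\rangle_1=O(1)$. The first identity then proves (1).

For (2), interpolation gives $|z^{(a)}|\lesssim\varrho^{2(j-a)}$ on $I$. For $r\sim\varrho$ we therefore have
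$$p_a\lesssim\varrho\quad(a<j),\qquad p_j\lesssim\varrho^{-1},\qquad\frac{|g|}r\lesssim\varrho,\qquad\frac{|g_a|}r\lesssim\varrho^{-1/2}\quad(a\le j).$$
A product containing $p_j$ also contains $|g|/r$. Hence $|\partial_t^j\mathcal G|\lesssim\varrho^{-3/2}$ for $r\sim\varrho$, and (4.6) yields
$$|\partial_t\langle w_j\rangle_\varrho|\lesssim\varrho^{-3/2},\qquad|\langle w_j\rangle_\varrho-z^{(j)}|\lesssim\varrho^{1/2}.$$
Integrating the first bound over $I$ proves (2). ∎

## 5. Radiation estimates

### 5.1. The first derivative

**Proposition 5.1.** *We have $\|g_1\|_{S(t_0,T)}<\infty$. Moreover, $z'$, $\mu_0$ and $\alpha_0$ are bounded, and*
$$[g]\lesssim R\big(|z'|+\min(1,R^{1/2})\big).\tag{5.1}$$

*Proof.* We first show that
$$\alpha_0^2\lesssim\mu_0\mu_1+\mu_0^2.\tag{5.2}$$
Let $C\lambda\le\varrho\le r_0$, with $C$ large. For $r\sim\varrho$ we have $p_0+|g|/r\lesssim\varrho^{-1/2}$. Thus (4.6) gives $|\langle w_1\rangle_\varrho|\lesssim\mu_0/\varrho$, and then
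$$|z'|\lesssim\mu_0/\varrho+\varrho\mu_1.$$
By (4.5), $\alpha_0(\varrho)\lesssim|z'|+\varrho\mu_1$. For $r\ge\varrho$ we have $[g]/R\le\mu_0/\varrho$. Hence
$$\alpha_0\lesssim\mu_0/\varrho+\varrho\mu_1.$$
This bound also holds for $\varrho<C\lambda$, since $\alpha_0\le\mu_0/\lambda$. Optimizing over $\varrho\le r_0$ proves (5.2).

By (4.1), $|z'|\lesssim\alpha_0$. Thus (4.3) gives
$$|\partial_rf_1|\lesssim\Pi\,(\mu_0\mu_1+\alpha_0^2).$$
Using (4.2) and (5.2), we obtain, for $t_0\le t_1<t<T$,
$$\|f_1\|_{N(t_1,t)}\lesssim1+\|\mu_0\|_{L^4(t_1,T)}\|g_1\|_{S(t_1,t)}.$$
Choose $t_1$ close to $T$. Proposition 3.3(2), with a constant $K$, then shows that $\|g_1\|_S$ is finite.

Lemma 4.4(1) bounds $z'$. For $\lambda\le\varrho\le r_0$, (4.5) now gives $\alpha_0(\varrho)\lesssim|z'|+\varrho^{1/2}$.

For $r\ge r_0$, we have $g_{rr}=-ig_1+O(1)$, and $g_1$ has bounded oscillation on unit intervals. So on each unit interval, $g_r$ is an affine function up to $O(1)$. Its $L^2$ norm is bounded, and hence so is its supremum. The remaining claims follow. ∎

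### 5.2. Higher derivatives

Put $Z(t)=\sup_{[t,T)}|z|$. For $m\ge1$, let $(\mathrm H_m)$ denote the following statement:
$$\|g_a\|_{S(t_0,T)}<\infty\quad\text{and}\quad|z^{(a)}|\lesssim Z^{1-\frac a{m+1/4}}\quad(0\le a\le m),\qquad Z\lesssim\tau^{m+\frac14}.$$

**Proposition 5.2.** *Suppose that the scale is non-bouncing and that $(\mathrm H_m)$ holds for some $m<L$. Put $j=m+1$. Then $\lambda\omega_a'$ is bounded for $a\le j$, and $\|g_j\|_{S(t_0,T)}<\infty$.*

*Proof.* We work on $[t_j,T)$ with $t_j$ close to $T$. The implicit constants below do not depend on $t_j$.

**Step 1. Terms of top order.** For $m=1$, we have $\lambda\omega_2'=|z'|^2\lesssim1$.

For $m\ge2$, put $\rho=|z|^{1/(2m)}$. The non-bouncing condition and $(\mathrm H_m)$ give
$$|z^{(a)}|\lesssim|z|^{1-a/m}=\rho^{2(m-a)}\qquad(a\le m).$$
Consequently
$$\omega_a\lesssim\rho^{-2a}\quad(a\le m),\qquad\omega_j'\lesssim\rho^{-2j},\qquad\lambda=\rho^{4m}.\tag{5.3}$$

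In both cases $\lambda\omega_a'\lesssim1$ for $a\le j$. Lemma 4.4(1) therefore gives $|z^{(j)}|\lesssim1+E_j$.

Since $\alpha_0$ and $\mu_0$ are bounded, the terms of (4.3) that contain $[g_j]$ or $|z^{(j)}|$ are $O(\Pi(1+E_j+\mu_j))$. By (4.2), their norm on $[t_j,t]$ is
$$\lesssim1+(T-t_j)^{1/4}\|g_j\|_{S(t_j,t)}.\tag{5.4}$$
From now on, we may replace $p_j$ by $p_j'=\lambda\omega_j'p_0^3$ and $\omega_j$ by $\omega_j'$ in (4.3).

**Step 2. The case $m=1$.** Put $b=|z'|^3/|z|$. For $r\le r_0$, (5.1) gives
$$r\Sigma_1\lesssim|z'|\,(|z'|+R^{1/2})\,R\,(p_0^3+R^3).$$
Inserting this in (4.5), and using $[g_1]/R\le\mu_1/r_0$ for $r\ge r_0$, we obtain
$$\alpha_1\lesssim1+\mu_1+E_2+|z'|^2/|z|.$$

The remaining terms of (4.3) fall into three groups.

- Terms with two factors $[g_1]$ are $O(\Pi\mu_1^2)$.
- Terms with one factor $[g_1]$ and one factor $p_1$ are $O(\Pi|z'|\alpha_1)$, as is the term $p_0^3|z'|\alpha_1(\lambda)$. Both are therefore $O(\Pi(1+\mu_1+E_2+b))$.
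- The other terms are $[g]p_1^2\pi_0^2$, $[g]p_2'\pi_0^3$ and $p_0^3|z|\omega_2'\alpha_0(\lambda)$. By (5.1), they are bounded by a constant times
$$[g]+p_0^3+p_0^3\frac{|z'|^2}{|z|}\big(|z'|+R^{1/4}\big)\lesssim[g]+p_0^3\langle y\rangle^{1/4}(1+b).$$

The function $p_0^3\langle y\rangle^{1/4}$ is bounded in $H_\lambda^*$. We may therefore apply Proposition 3.3(2) with a multiple of
$$K(t)=\Big(K_0^2+\int_{t_2}^tb^2\Big)^{1/2},\qquad K_0=1+E_2(t_2).$$
The growth condition on $K$ holds because $\partial_sK^2=|z|^2|z'|^6\to0$. We obtain
$$\|g_2\|_{S(t_2,t)}+|z''(t)|\lesssim K(t).\tag{5.5}$$

It remains to bound $K$. By the non-bouncing condition and $(\mathrm H_1)$, we may assume that
$$|z|\ge Z^{11/10}\gtrsim|z'|^{11/2}.$$
Fix $t$ with $\beta=|z'(t)|>0$. Since $z'\to0$, there is a first time $t'\in(t,T)$ at which $|z'(t')-z'(t)|=\beta/2$.

On $[t,t']$, the component of $z$ in the direction of $z'(t)$ increases with speed at least $\beta/2$. Also $|z|\gtrsim\beta^{11/2}$ there. It follows that
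$$t'-t\le\frac{4Z(t)}\beta,\qquad\int_t^{t'}b^2\lesssim\beta^5\int_{\mathbb R}\frac{dx}{\max(|x|,\beta^{11/2})^2}\lesssim\beta^{-1/2}.$$
Thus $K(t')\lesssim\beta^{-1/4}K(t)$. Integrating the bound on $z''$ in (5.5) over $[t,t']$ gives
$$\beta^{9/4}\lesssim K(t)Z(t).$$
Using $\beta\lesssim Z^{1/5}$, we conclude that
$$(K^2)'=\frac{\beta^6}{|z|^2}\lesssim K^2\,\frac{Z^2}{|z|^2}\,\beta^{3/2}\lesssim K^2Z^{1/10}.$$
Gronwall's inequality bounds $K$, which completes the case $m=1$.

**Step 3. Inner bounds for $m\ge2$.** We claim that, for a small constant $c>0$,
$$\alpha_a(c\rho)\lesssim\rho^{2(m-a-1)}\quad(a<m),\qquad\alpha_m(c\rho)\lesssim\rho^{-2}+E_j.\tag{5.6}$$

Fix $t$. Suppose that, for some $\varrho\in[\lambda,c\rho]$,
$$\sup_{r\le\varrho}|g_a|\le\rho^{2(m-a)}\qquad(1\le a\le m).\tag{5.7}$$
This holds for $\varrho=\lambda$, because there $|g_a|\lesssim\lambda^{1/2}=\rho^{2m}$.

We prove $\alpha_a(\varrho)\lesssim\rho^{2(m-a-1)}$ by induction on $a<m$, with constants independent of $c$. For $r\le\varrho$, the bounds already obtained and (5.3) give
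$$p_n\lesssim\frac{\rho^{2(m-n)}}R\quad(n\le m),\qquad[g_n]\lesssim R\rho^{2(m-n-1)}\lesssim\frac{\rho^{2(m-n)}}R\quad(n<a).\tag{5.8}$$
Use the first bound on $[g_n]$ for one factor of each product, and the second for the others. This gives
$$\Sigma_a\lesssim R^{-3}\rho^{2(5m-a-1)}.$$
The last term of (4.5) is thus $\lesssim\lambda^{-2}\rho^{2(5m-a-1)}=\rho^{2(m-a-1)}$. The other terms obey the same bound by (5.3) and (5.7). This completes the induction.

For $r\le\varrho$ we now have $|g_a|\lesssim c^2\rho^{2(m-a)}$ when $a<m$, and $|g_m|\lesssim\rho^{1/2}$. For small $c$ these bounds improve (5.7). By continuity in $\varrho$, they hold up to $\varrho=c\rho$.

Finally, (4.5) with $a=m$, together with $|z^{(j)}|\lesssim1+E_j$, gives the second bound in (5.6).

**Step 4. Conclusion for $m\ge2$.** Since $2m>j$, a product of order $j$ has at most one factor of index $m$.

For $r\le c\rho$, use (5.6) and (5.8), together with $p_j'\lesssim\rho^{-2}/R$. Every remaining product is bounded by a constant times
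$$R^{-3}\rho^{2(5m-j-1)}(1+\rho^2E_j)=p_0^3\,\rho^{2(m-2)}(1+\rho^2E_j)\lesssim p_0^3(1+E_j).$$
The remaining terms in the first sum of (4.3) obey the same bound for all $r$.

For $r\ge c\rho$, the factors $p_a$ with $a<m$ and the factor $p_j'$ are bounded. If $p_m\lesssim R^{-1}$ occurs, then another factor $\pi_{a_i}$ has index $0$ and is $O(R)$. Hence every remaining product is bounded by a constant times
$$[g_{a_0}]\Big(1+\sum_{a\le m}\mu_a\Big)^4,\qquad a_0\le m.$$
This belongs to $L^1L^2$ by $(\mathrm H_m)$.

Therefore $\|f_j\|_{N(t_j,t)}$ satisfies the bound (5.4). Proposition 3.3(2), with a constant $K$, completes the proof. ∎

## 6. Classification of single-bubble blow-up

*Proof of Theorem 1.3.* By Proposition 5.1, $E_1$ and $\mu_0$ are bounded. Hence $u-W_z=g/r$ converges in $\dot H^1$ and is bounded in $L^\infty$.

We argue by induction on $j\le L$. Suppose that either $j=1$ or $(\mathrm H_{j-1})$ holds. By Proposition 5.1 or 5.2, $\|g_j\|_S$ is finite and Lemma 4.4 applies.

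In particular, $z^{(j)}$ is bounded and all lower derivatives of $z$ tend to zero. Thus $Z\lesssim\tau^j$. Applying Lemma 4.4(2) on $I=[t,T)$, we find $c_j\in\mathbb C$ such that
$$z(t)=c_j(T-t)^j+O\big((T-t)^{j+\frac14}\big).$$
If $c_j\ne0$, we obtain the quantized regime with $k=j$, $c_*=|c_j|^2$ and $\gamma^*=\arg c_j$.

If $c_j=0$, then $Z\lesssim\tau^{j+1/4}$. Put $\varrho^2=cZ(t)^{1/(j+1/4)}$, with $c$ so small that $I=[t,t+\varrho^2]$ lies in $[t,T)$. On this interval,
$$\sup_I|z|\lesssim\varrho^{2j+\frac12},\qquad\operatorname{osc}_Iz^{(j)}\lesssim\varrho^{1/2},$$
by Lemma 4.4(2). Comparing $z$ with its Taylor polynomial gives $|z^{(a)}(t)|\lesssim\varrho^{2(j-a)+1/2}$ for $a\le j$. Thus $(\mathrm H_j)$ holds.

If the induction reaches $(\mathrm H_L)$, then $\lambda=|z|^2\lesssim\tau^{2L+1/2}$, which is the exotic regime. ∎

*Proof of Corollaries 1.4 and 1.5.* If the scale is non-bouncing, apply Theorem 1.3 for every $L$. If it is bouncing, the quantized regime is impossible, and the case $L=1$ gives $\lambda\lesssim\tau^{5/2}$. This proves Corollary 1.4.

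In Corollary 1.5, the case $L=1$ of the theorem gives $\nu\ge2$. Hence $\sup_{[t,T)}\lambda_*=\tau^{\nu+o(1)}$, and the scale is non-bouncing. The exotic regime is excluded by $\nu<2L+\frac12$. ∎

## 7. Proof of the linear estimate

We prove Proposition 3.3. We first choose $J$ large and then take $\delta_1\ll J^{-1}$. On an $s$-interval of length $O(J)$, the parameter $z$ changes by a factor $1+O(J\delta_1)$.

The function $v=h_r$, extended evenly in $r$, solves
$$iv_t+v_{rr}+B_zv=f_r.$$
Fix $t_1$. Put $s_1=s(t_1)$, and let $D$ be the right side of (3.3). Unless stated otherwise, norms are taken on $[t_0,t_1]$.

### 7.1. Local decay

**Step 1. Removal of the data and the forcing.** Let $\sigma_\lambda=\lambda^{-2}\langle r/\lambda\rangle^{-4}$, and solve
$$i\partial_tv_0+\partial_r^2v_0+i\sigma_\lambda v_0=f_r,\qquad v_0(t_0)=v(t_0).$$
The mass identity
$$\tfrac12\partial_t\|v_0\|_{L^2}^2+\|v_0\|_{H_\lambda}^2=\operatorname{Im}\int f_r\bar v_0$$
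gives $\|v_0\|_X\lesssim D$.

The difference $v_1=v-v_0$ has zero data and solves
$$i\partial_tv_1+\partial_r^2v_1+F=0,\qquad F=B_zv_1+G,\qquad G=B_zv_0-i\sigma_\lambda v_0.$$
By (2.1), $\|G\|_Y\lesssim D$. Extend $v_1$, $F$ and $G$ by zero for $t<t_0$, and extend $z$ as a constant there. With $\psi=v_1(\cdot,0)$, causality gives
$$v_1=\mathcal D(F,\psi),\qquad\mathcal T(F,\psi)=0\qquad\text{for }t\le t_1.$$

**Step 2. The boundary value.** Put $m(t)=|\psi(t)|+\int r|F(t,r)|\,dr$. We claim that
$$\|\lambda^{-1/2}m\|_{L^2(s\le s_1-1)}\lesssim\|v_1\|_X+D.\tag{7.1}$$
For the integral term, this follows from $\int r|F|\,dr\lesssim\lambda^{1/2}\|F\|_{H_\lambda^*}$.

For $\psi$, work on a unit $s$-interval and rescale so that $\lambda\sim1$. Let $\Theta(t,r)$ be a cutoff that is even in $r$ and equals $1$ near the corresponding segment of $r=0$. Write the equation for $\Theta v_1$ with $i\Theta v_1$ added to both sides. Its Green function is $G_k$ with $k^2=\omega+i$, and
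$$|G_k(0,r')|+|\partial_{r'}G_k(0,r')|\lesssim1.$$
Integrate by parts in the term $2\Theta_r\partial_rv_1$ and use Plancherel. This bounds $\|\Theta v_1(\cdot,0)\|_{L^2}$ by the $L^2$ norms of $v_1$ and $F$ on the support of $\Theta$. Summing over the unit intervals proves (7.1).

**Step 3. Commutation with time cutoffs.** As operators in time, the multipliers in (3.1) are causal. At a time lag $\sigma>0$ their kernels have the following bounds:

| Multiplier | Kernel bound |
|---|---|
| $k^{-1}\sin(kr_<)e^{ikr_>}$ | $Crr'\sigma^{-3/2}$ |
| $e^{ikr}$ | $Cr\sigma^{-3/2}$ |
| $ik$ | $C\sigma^{-3/2}$ |

These are the Dirichlet Schrödinger kernel, its boundary kernel, and the kernel of a half-derivative.

Let $\eta(t)$ be a Lipschitz cutoff supported in $t\le t_1$. Commuting with $\eta$ multiplies each kernel by $\eta(t')-\eta(t)$ and makes it absolutely integrable. One can justify this by replacing $i$ in the equation with a nearby complex number of dissipative sign and passing to the limit.

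For $e=\mathcal D(\eta F,\eta\psi)-\eta v_1$, we obtain
$$\frac{|e(t,r)|}r+|\mathcal T(\eta F,\eta\psi)(t)|\lesssim c_\eta(t):=\int_{t'<t}\frac{|\eta(t)-\eta(t')|}{(t-t')^{3/2}}\,m(t')\,dt'.\tag{7.2}$$

Take $\eta_n=\eta_*(s/J-n)$, where $\eta_*$ is smooth, is supported in $[-1,1]$, and equals $1$ on $[-\frac12,\frac12]$. We use the integers $n\ge0$ with $(n+1)J\le s_1-1$. Let $z_n$ and $\lambda_n$ be the values of $z$ and $\lambda$ at $s=nJ$.

Apply Lemma 3.2, with parameter $z_n$, to $\mathcal D(\eta_nF,\eta_n\psi)$. By (2.1) and (7.2),
$$\|\eta_nv_1\|_X\lesssim\|\eta_nG\|_Y+J\delta_1\|\eta_nv_1\|_X+\lambda_n^{1/2}\|c_{\eta_n}\|_{L^2(\mathbb R)}.\tag{7.3}$$

**Step 4. Summation.** We claim that
$$\sum_n\lambda_n\|c_{\eta_n}\|_{L^2}^2\lesssim J^{-1}\|\lambda^{-1/2}m\|_{L^2(s\le s_1-1)}^2.\tag{7.4}$$
Times $t'$ after the support of $\eta_n$ do not contribute to $c_{\eta_n}$. We split the other times into two ranges.

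Suppose first that $s(t')\ge(n-2)J$. Then $\lambda(t')\sim\lambda_n$, and the kernel is bounded by a constant times
$$\sigma^{-3/2}\min\big(1,\sigma/(J\lambda_n^2)\big).$$
Its $L^1$ norm is $O(J^{-1/2}\lambda_n^{-1})$. Young's inequality and the bounded overlap of the windows give (7.4) for this range.

Suppose next that $s(t')<(n-2)J$. Then $t\in\operatorname{supp}\eta_n$, and
$$t-t'\gtrsim J\max\big(\lambda(t)^2,\lambda(t')^2\big).$$
On this set, the kernel acting on $\lambda^{-1/2}m$ is
$$\lambda(t)^{1/2}\lambda(t')^{1/2}(t-t')^{-3/2}\lesssim J^{-1/4}\min\big(\lambda(t),\lambda(t')\big)^{1/2}(t-t')^{-5/4}.$$
Its integral in either variable is $O(J^{-1/2})$. Schur's test completes the proof of (7.4).

The sets $\{\eta_n=1\}$ cover $0\le s\le s_1-3J$. On the remaining interval, $\|v_1\|_{X(I(t_1))}\lesssim D$. Combining (7.1), (7.3) and (7.4), we find
$$\|v_1\|_X^2\lesssim D^2+\big(J^2\delta_1^2+J^{-1}\big)\|v_1\|_X^2.$$
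Our choice of $J$ and $\delta_1$ gives $\|v\|_X\lesssim D$. The mass identity for $v$ then gives $\|v\|_{L^\infty L^2}\lesssim D$.

### 7.2. The Strichartz norm

Split $f_r$ into its parts in $L^1L^2$ and $Y$, and write $v=v_{\rm lin}+v_2$. Here $v_{\rm lin}$ is the free even solution carrying the data and the $L^1L^2$ part of the forcing. The function $v_2$ is the retarded even solution of
$$i\partial_tv_2+\partial_r^2v_2+F=0,$$
for a new source $F$ supported in $[t_0,t_1]$. We have
$$\|v_{\rm lin}\|_{L^4L^\infty}\lesssim D,\qquad\|rF\|_{L^2L^2}\lesssim\|F\|_Y\lesssim D.$$

Put $M(t)=\int_0^\infty F\,dr$ and $\mathcal M=\|M\|_{\dot H^{-1/4}(\mathbb R)}$. The latter is finite, since $M\in L^2$ has compact support. We first show that $\mathcal M\lesssim D$.

Write
$$G_k(r,r')=\frac ik+\gamma_k(r)+\gamma_k(r')+O(r_<),\qquad\gamma_k(r)=\frac ik(e^{ikr}-1).$$
Here $\|\gamma_k/r\|_{L^2}\lesssim|k|^{-1/2}$. By Hardy's inequality,
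$$\iint r_<\,|\hat F(r)||\hat F(r')|\,dr\,dr'\lesssim\|r\hat F\|_{L^2}^2.$$
The number $i/k$ always lies in the closed first quadrant and has modulus $|\omega|^{-1/2}$. Plancherel therefore yields
$$\mathcal M^2\lesssim\Big|\iint v_2\bar F\Big|+\mathcal MD+D^2.\tag{7.5}$$

For a free even wave $\Phi$, Plancherel in time gives
$$\|\Phi(\cdot,0)\|_{\dot H^{1/4}}+\Big\|\frac{\Phi-\Phi(\cdot,0)}r\Big\|_{L^2L^2}\lesssim\|\Phi(0)\|_{L^2}.\tag{7.6}$$
Multiplication by the indicator of a half-line is bounded on $\dot H^{1/4}$. So (7.6) and Duhamel's formula give
$$\Big|\iint v_{\rm lin}\bar F\Big|\lesssim(\mathcal M+D)D.$$
Also $|\iint v\bar F|\le\|v\|_X\|F\|_Y\lesssim D^2$. Inserting these two bounds in (7.5) proves $\mathcal M\lesssim D$.

Now split $F=(F-M\delta_{r=0})+M\delta_{r=0}$. The dual of the second bound in (7.6), the Strichartz estimate and the Christ–Kiselev lemma show that the first source contributes $O(\|rF\|_{L^2L^2})$ to $\|v_2\|_{L^4L^\infty}$.

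The second source contributes
$$\frac1{2\pi}\int\frac ik\,e^{ikr-i\omega t}\hat M(\omega)\,d\omega.$$
The part with $\omega>0$ is a free wave on $\mathbb R$ whose data have $L^2$ norm $O(\mathcal M)$.

For $\omega<0$, the multiplier $e^{-r|\omega|^{1/2}}$ is convolution in time with a symmetric decreasing probability density. This part is therefore dominated, uniformly in $r$, by the maximal function of its value at $r=0$. That value has norm $O(\mathcal M)$ in $\dot H^{1/4}\subset L^4$.

Thus $\|v\|_{L^4L^\infty}\lesssim D$, and (3.3) is proved.

### 7.3. Removal of the terminal term

Regard $K$ as a function of $s$. Put
$$\mathcal S(s)=\|h\|_{S(t_0,t(s))},\qquad\Xi(s)=\|v\|^2_{X(t_0,t(s))}.$$
For small $\epsilon_1$, (3.3) gives, with an absolute constant $C>1$,
$$\Xi(s)\le\mathcal S(s)^2\le CK(s)^2+C\big(\Xi(s)-\Xi(s-3J)\big).\tag{7.7}$$

We first obtain a rough bound. On $I(t(s))$, local smoothing bounds the rescaled function $\tilde v=\bar z\,v(t,\lambda\,\cdot)$ in $L^2_sH^{1/2}(0,n)$ by $C_n(\mathcal S+K)$, for every $n$.

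Fix $\epsilon>0$. By Rellich's theorem and the decay of the weight in $H_1$, there are an integer $n$ and finitely many $\varphi_i\in C_c^\infty((0,\infty))$ such that
$$\|\tilde v\|_{H_1}\le\epsilon\|\tilde v\|_{L^2}+\epsilon C_n^{-1}\|\tilde v\|_{H^{1/2}(0,n)}+\sum_i\Big|\int\tilde v\varphi_i\Big|.$$
The last sum is at most $e^{o(s)}$, by (3.4) and an integration by parts. Taking $\epsilon$ small in (7.7), we get
$$\mathcal S(s)\lesssim K(s)+e^{o(s)}.\tag{7.8}$$

Next, (7.7) can be rearranged as
$$\Xi(s)\le\theta\,\Xi(s+3J)+K(s+3J)^2,\qquad\theta=1-C^{-1}.$$
Choose $\epsilon_1$ so that $\theta e^{6J\epsilon_1}<1$, and iterate. By (7.8), $\theta^n\,\Xi(s+3nJ)\to0$. Hence $\Xi(s)\lesssim K(s)^2$, and (7.7) gives $\mathcal S(s)\lesssim K(s)$. This completes the proof of Proposition 3.3. ∎

## References

[CK] M. Christ and A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001).

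[CL] E. Coddington and N. Levinson, *Theory of Ordinary Differential Equations*, McGraw-Hill, 1955.

[CS] P. Constantin and J.-C. Saut, *Local smoothing properties of dispersive equations*, J. Amer. Math. Soc. 1 (1988).

[DM] T. Duyckaerts and F. Merle, *Dynamic of threshold solutions for energy-critical NLS*, Geom. Funct. Anal. 18 (2009).

[JK] U. Jeong and T. Kim, *Classification for the 2-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension 6*, arXiv:2609.27683.

[JKKK] U. Jeong, K. Kim, T. Kim and S. Kwon, *Classification of single-bubble blow-up solutions for Calogero–Moser derivative nonlinear Schrödinger equation*, arXiv:2601.07410.

[Ka] I. Kadar, *Smooth finite time singularity formation without quantization*, arXiv:2603.14985.

[KeM] C. Kenig and F. Merle, *Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schrödinger equation in the radial case*, Invent. Math. 166 (2006).

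[Ki1] K. Kim, *Rigidity of smooth finite-time blow-up for equivariant self-dual Chern–Simons–Schrödinger equation*, J. Eur. Math. Soc. (2025).

[Ki2] T. Kim, *Smooth radial quantized Type II blow-up for the three-dimensional energy-critical nonlinear Schrödinger equation*, arXiv:2610.26127.

[KiM] K. Kim and F. Merle, *On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation*, Comm. Pure Appl. Math. 78 (2025).

[KS] J. Krieger and W. Schlag, *Stable manifolds for all monic supercritical focusing nonlinear Schrödinger equations in one dimension*, J. Amer. Math. Soc. 19 (2006).

[LY] D. Li and K. Yang, *The linearized cubic NLS has no embedded eigenvalue*, preprint, 2025.

[Mi] N. Mizoguchi, *Rate of type II blowup for a semilinear heat equation*, Math. Ann. 339 (2007).

[MST] J. Metcalfe, J. Sterbenz and D. Tataru, *Local energy decay for scalar fields on time dependent non-trapping backgrounds*, Amer. J. Math. 142 (2020).

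[NR] K. Nakanishi and T. Roy, *Global dynamics above the ground state for the energy-critical Schrödinger equation with radial data*, Commun. Pure Appl. Anal. 15 (2016).

[OP] C. Ortoleva and G. Perelman, *Nondispersive vanishing and blow up at infinity for the energy critical nonlinear Schrödinger equation in $\mathbb R^3$*, Algebra i Analiz 25 (2013).

[P] G. Perelman, *On the formation of singularities in solutions of the critical nonlinear Schrödinger equation*, Ann. Henri Poincaré 2 (2001).

[S] T. Schmid, *Blow up dynamics for the 3D energy-critical nonlinear Schrödinger equation*, arXiv:2308.01883.

[T] T. Tao, *Nonlinear Dispersive Equations: Local and Global Analysis*, CBMS 106, Amer. Math. Soc., 2006.
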